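\documentclass[11pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A short proof that polyhedral billiards have zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an elementary proof of B\'edaride's theorem that the billiard in a
convex polyhedron of $\R^3$ has zero topological entropy. The proof uses only
linear algebra and works in every dimension.
\end{abstract}

\section{Introduction}

Let a particle travel in straight lines inside a convex polyhedron $P$ and
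bounce elastically off the boundary. Writing down the faces that it hits, one
after the other, turns its orbit into a word. Let $p(n)$ be the number of words
of length $n$ obtained in this way. How fast can $p(n)$ grow? For the cube of
$\R^d$ its order is $n^{3d-3}$ \cite{BH}. For an arbitrary polyhedron the first
quantity to determine is the exponential growth rate of $p(n)$, which is the
topological entropy of the billiard map $T$.

For polygons this entropy vanishes. Proofs were given by Katok \cite{Ka}, by
Galperin, Kr\"uger and Troubetzkoy \cite{GKT}, and by Gutkin and Haydn
\cite{GH}. B\'edaride \cite{Be} extended the result to convex polyhedra of
$\R^3$. Like Katok, he applies the variational principle to the associated
subshift. The main difficulty is then to handle the measures carried by
singular orbits, which he does by studying the lines that meet several edges.
He points out that these measures are not covered by \cite{GKT}, and that his
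method does not extend as it stands to higher dimensions.

Here we count the words directly, without invariant measures and without
singular orbits. We prove the following statement, whose case $d=3$ is the main
theorem of \cite{Be}.

\begin{theorem}\label{main}
For every $d\geq 2$, the billiard map $T$ of a convex polyhedron of $\R^d$
satisfies
$$h_{top}(T)=\lim_{n\to+\infty}\frac{\log p(n)}{n}=0.$$
\end{theorem}

We know of no earlier proof for general convex polyhedra when $d\geq4$.

\subsection{Overview of the proof}

We represent a line by its Pl\"ucker coordinates. Reflections then act by linear
maps, and the norm of a product of $n$ of them is polynomial in $n$. In
Section~\ref{sec:sep} we show that two orbits with different codes are separated
by a linear form, which is read off from the first place where the codes differ.

The rank of a set of words is the dimension of the space spanned by the forms
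that separate its elements. In Section~\ref{sec:rank} we cut a set of rank $r$
into polynomially many pieces, in each of which the continuations of any prefix
by $k$ letters have rank at most $r-1$. Hence sets of rank $r$ have no larger
exponential growth rate than sets of rank $r-1$. A set of rank zero contains at
most one word, and the theorem follows in Section~\ref{sec:proof}.

\section{Background and notations}

\subsection{Definitions}

The polyhedron $P\subset\R^d$ is compact and convex, with nonempty interior. Its
faces of codimension one are labelled by the letters $1,\dots,N$. We write $s_a$
for the reflection in the hyperplane of the face $a$; it acts on points and on
vectors.

\begin{definition}
A \emph{regular orbit} of length $n$ is a sequence
$(m_i,\theta_i)_{1\leq i\leq n}$ such that

$\bullet$ the point $m_i$ lies in the relative interior of a face $a_i$, and the
incoming velocity $\theta_i$ is a unit vector, transverse to this face and
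pointing out of $P$;

$\bullet$ for $i<n$ we have $\theta_{i+1}=s_{a_i}\theta_i$ and
$m_{i+1}\in m_i+\R_{>0}\,\theta_{i+1}$.

\noindent
The billiard map $T$ sends each term of the sequence to the next one. The
\emph{code} of the orbit is the word $a_1\dots a_n$.
\end{definition}

\subsection{Coding}

Let $L_n$ be the set of codes of regular orbits of length $n$, and let
$p(n)=\#L_n$. Every factor of a code is a code. Thus $p(n+k)\leq p(n)p(k)$, and
the limit
$$h_{top}(T)=\lim_{n\to+\infty}\frac{\log p(n)}{n}$$
exists. As in \cite{Be}, we take it as the definition of the entropy of $T$.

The subshift $\Sigma$ studied in \cite{Be} is the closure of the set of codes of
bi-infinite regular orbits. Taking the closure creates no new finite word, so
the words of length $n$ of $\Sigma$ all belong to $L_n$. Theorem~\ref{main}
therefore says in particular that the shift on $\Sigma$ has zero topological
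entropy.

\subsection{Notations}

We identify a point $m$ with $(m,1)\in\R^{d+1}$ and a velocity $\theta$ with
$(\theta,0)\in\R^{d+1}$. Each $s_a$ is then a linear map of $\R^{d+1}$. Let
$f_a\in\R^{d+1}$ be the vector such that $\langle f_a,m\rangle$ is the signed
distance from $m$ to the hyperplane of the face $a$, counted positively inside
$P$.

Let $V=\Lambda^2\R^{d+1}$. This space has dimension $D=d(d+1)/2$, and it is
Euclidean for the scalar product
$$\langle x\wedge y,\,x'\wedge y'\rangle
=\langle x,x'\rangle\langle y,y'\rangle-\langle x,y'\rangle\langle y,x'\rangle .$$
The element $m\wedge\theta$ of $V$ does not change when $m$ moves in the
direction $\theta$. Its components are the Pl\"ucker coordinates of the line
$m+\R\theta$.

Define $A_a:V\to V$ by $A_a(x\wedge y)=s_ax\wedge s_ay$. For a word
$u=a_1\dots a_j$ put $A_u=A_{a_j}\cdots A_{a_1}$, the identity if $u$ is empty.
We denote the adjoint of $A_u$ by $A_u^*$.

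\subsection{Related results}

Buzzi \cite{Bu1} bounded the entropy of piecewise affine maps in terms of their
expansion and of the number of cells that meet at one point. He later proved
that piecewise isometries have zero entropy in all dimensions \cite{Bu2}.
Kruglikov and Rypdal \cite{KR} showed that the number of cells meeting at a
point can grow exponentially only if the map expands angles exponentially.

The scheme of Section~\ref{sec:rank} (cover by small balls, read the words in
blocks, descend by one dimension) comes from these papers. The rank of a set of
words replaces their multiplicities and the tower of sphere bundles of
\cite{KR}. In its usual coordinates the billiard map is not piecewise affine,
and it is Section~\ref{sec:sep} that makes the scheme applicable. The fact behind
that section, that the side on which one line passes another is the sign of a
linear form in Pl\"ucker coordinates, is classical; see for instance
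\cite{CEGSS}. No result of these papers is used below.

\section{Orbits with different codes}\label{sec:sep}

Put $c=\max_a|s_a(0)|$, where $0$ is the origin of $\R^d$, and $K_n=(1+cn)^2$.

\begin{lemma}\label{norm}
If $u$ has length at most $n$, then $A_u^*$ is invertible, and both $A_u^*$ and
its inverse have norm at most $K_n$.
\end{lemma}

\begin{proof}
A product $g$ of at most $n$ of the reflections $s_a$ is an isometry
$m\mapsto Rm+t$ of $\R^d$, with $R$ orthogonal and $|t|\leq cn$. As a linear map
of $\R^{d+1}$ it has norm at most $1+cn$. The map that it induces on $V$ has norm
at most $\|g\|^2\leq K_n$. Both $A_u$ and $A_u^{-1}$ are induced by such
products, and taking adjoints preserves norms.
\end{proof}

For each $w\in L_n$ choose one regular orbit with code $w$, and put
$z_w=m_1\wedge\theta_1$.

\begin{definition}
Let $w,w'$ be distinct words of the same length. Write $w=ua\dots$ and
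$w'=ub\dots$, where $a\neq b$ are letters. The \emph{separating vector} of $w$
and $w'$ is
$$e(w,w')=A_u^*(f_a\wedge f_b)\in V.$$
\end{definition}

Clearly $e(w',w)=-e(w,w')$. Moreover $A_{ux}^*=A_u^*A_x^*$ for all words $u,x$.
Hence, if $v,v'$ are distinct words of the same length,
\begin{equation}\label{prefix}
e(uv\dots,\,uv'\dots)=A_u^*\,e(v,v').
\end{equation}

\begin{lemma}\label{sep}
For distinct $w,w'\in L_n$ we have
$$\langle e(w,w'),z_w\rangle>0>\langle e(w,w'),z_{w'}\rangle .$$
\end{lemma}

\begin{proof}
Let $(m_i,\theta_i)$ be the orbit chosen for $w=a_1\dots a_n$. Since $s_{a_i}$
fixes $m_i$,
$$m_{i+1}\wedge\theta_{i+1}=m_i\wedge\theta_{i+1}=A_{a_i}(m_i\wedge\theta_i).$$
Write $w=ua\dots$ and $w'=ub\dots$ with $a\neq b$, and let $(m,\theta)$ be the
term of this orbit that corresponds to the letter $a$ following $u$. By the
formula above, $A_uz_w=m\wedge\theta$.

We have $\langle f_a,m\rangle=0$ and $\langle f_a,\theta\rangle<0$. Also
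$\langle f_b,m\rangle>0$, because $P$ is convex and $m$ is interior to the face
$a$. Therefore
$$\langle e(w,w'),z_w\rangle=\langle f_a\wedge f_b,\,m\wedge\theta\rangle
=-\langle f_a,\theta\rangle\langle f_b,m\rangle>0 .$$
Exchanging $w$ and $w'$ gives the second inequality.
\end{proof}

\begin{remark}
For $d=3$, unfold $P$ along $u$ and consider the line where the planes of the
faces $a$ and $b$ of the last copy meet, possibly at infinity. The lemma says
that the two unfolded orbits pass on opposite sides of this line.
\end{remark}

\section{Sets of words of bounded rank}\label{sec:rank}

\subsection{Definitions}

\begin{definition}
For $W\subset L_n$, let $E(W)\subset V$ be the span of the vectors $e(w,w')$,
where $w,w'$ are distinct words of $W$. The \emph{rank} of $W$ is $\dim E(W)$.
We denote by $p_r(n)$ the largest cardinality of a subset of $L_n$ of rank at
most $r$.
\end{definition}

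Separating vectors are nonzero by Lemma~\ref{sep}, and $\dim V=D$. Thus
\begin{equation}\label{ends}
p_0(n)=1,\qquad p_D(n)=p(n).
\end{equation}

\begin{lemma}\label{basis}
For each $k$ there is a constant $M_k\geq1$ with the following property. If
$U\subset L_k$, then every $x\in E(U)$ can be written $x=\sum c_ie_i$, where the
$e_i$ are separating vectors of pairs of words of $U$ and
$$\sum|c_i|\,|e_i|\leq M_k|x|.$$
\end{lemma}

\begin{proof}
Choose a basis $(e_i)$ of $E(U)$ among these separating vectors. Then
$\sum|c_i|\,|e_i|$ is a norm on $E(U)$, so it is bounded by a multiple of the
Euclidean norm. There are only finitely many sets $U\subset L_k$.
\end{proof}

\subsection{Key point}

\begin{proposition}\label{key}
For $1\leq r\leq D$ and $1\leq k\leq n$ we have
$$p_r(n)\leq (6M_kK_n^2)^r\,N^k\,p_{r-1}(k)^{n/k}.$$
\end{proposition}

\begin{proof}
Let $W\subset L_n$ have rank at most $r$. We may assume $\#W\geq2$. Put $E=E(W)$
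and $\eps=1/(2M_kK_n^2)$.

\medskip
$\bullet$ \emph{We cut $W$ into pieces.} For $w\in W$, the orthogonal projection
of $z_w$ on $E$ is nonzero by Lemma~\ref{sep}. Let $y_w$ be this projection
divided by its norm. The separating vectors of $W$ lie in $E$, so for distinct
$w,w'\in W$ we still have
$$\langle e(w,w'),y_w\rangle>0>\langle e(w,w'),y_{w'}\rangle .$$
By the usual volume argument, a maximal $\eps$-separated subset $Y$ of the unit
sphere of $E$ has at most $(3/\eps)^r=(6M_kK_n^2)^r$ points. The sets
$$W_y=\{w\in W:\ |y_w-y|\leq\eps\},\qquad y\in Y,$$
cover $W$. So it is enough to fix $y\in Y$ and to prove that
$\#W_y\leq N^kp_{r-1}(k)^{n/k}$.

If $w,w'\in W_y$ are distinct, the linear form $\langle e(w,w'),\cdot\,\rangle$
takes both signs on the closed ball of centre $y$ and radius $\eps$. Hence
\begin{equation}\label{small}
|\langle e(w,w'),y\rangle|\leq\eps\,|e(w,w')| .
\end{equation}

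\medskip
$\bullet$ \emph{The rank drops inside a piece.} Let $u$ be a word of length at
most $n-k$, possibly empty, and let
$$U=\{v\in L_k:\ uv\text{ is a prefix of a word of }W_y\}.$$
We claim that $U$ has rank at most $r-1$.

By \eqref{prefix}, the injective map $A_u^*$ sends each separating vector of $U$
to a separating vector of $W_y$. In particular it sends $E(U)$ into $E$. If the
claim were false, we would have $\dim E(U)\geq r\geq\dim E$, so $A_u^*$ would
map $E(U)$ onto $E$. Then $y=A_u^*x$ for some $x\in E(U)$, and $|x|\leq K_n$ by
Lemma~\ref{norm}. Write $x=\sum c_ie_i$ as in Lemma~\ref{basis}. Applying
\eqref{small} to each vector $A_u^*e_i$, and then Lemma~\ref{norm}, we get
$$1=\langle y,y\rangle=\sum c_i\langle A_u^*e_i,y\rangle
\leq\eps K_n\sum|c_i|\,|e_i|\leq\eps M_kK_n^2=\frac12 .$$
This contradiction proves the claim.

\medskip
$\bullet$ \emph{We count the words of a piece.} Read a word of $W_y$ from left to
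right in blocks of $k$ letters. By the claim, once the preceding blocks are
known there are at most $p_{r-1}(k)$ possibilities for the next one. There are
$\lfloor n/k\rfloor$ complete blocks, followed by fewer than $k$ letters. Thus
$\#W_y\leq N^kp_{r-1}(k)^{n/k}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

For $0\leq r\leq D$ put
$$h_r=\limsup_{n\to+\infty}\frac{\log p_r(n)}{n}.$$
Let $r\geq1$. Fix $k$ and let $n$ tend to infinity in Proposition~\ref{key}.
Since $K_n$ is a polynomial in $n$, we obtain
$$h_r\leq\frac{\log p_{r-1}(k)}{k}.$$
Letting $k$ tend to infinity gives $h_r\leq h_{r-1}$. By \eqref{ends} we conclude
that
$$0\leq h_{top}(T)=h_D\leq h_{D-1}\leq\dots\leq h_0=0 .\eqno\square$$

\begin{thebibliography}{CEGSS96}

\bibitem[Be07]{Be}
N.~B\'edaride.
\newblock Entropy of polyhedral billiard.
\newblock \emph{Discrete Contin. Dyn. Syst.}, 19:89--102, 2007.
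arXiv:1204.6556.

\bibitem[BH07]{BH}
N.~B\'edaride and P.~Hubert.
\newblock Billiard complexity in the hypercube.
\newblock \emph{Ann. Inst. Fourier}, 57:719--738, 2007.

\bibitem[Bu97]{Bu1}
J.~Buzzi.
\newblock Intrinsic ergodicity of affine maps in $[0,1]^d$.
\newblock \emph{Monatsh. Math.}, 124:97--118, 1997.

\bibitem[Bu01]{Bu2}
J.~Buzzi.
\newblock Piecewise isometries have zero topological entropy.
\newblock \emph{Ergodic Theory Dynam. Systems}, 21:1371--1377, 2001.

\bibitem[CEGSS96]{CEGSS}
B.~Chazelle, H.~Edelsbrunner, L.~J. Guibas, M.~Sharir and J.~Stolfi.
\newblock Lines in space: combinatorics and algorithms.
\newblock \emph{Algorithmica}, 15:428--447, 1996.

\bibitem[GKT95]{GKT}
G.~Galperin, T.~Kr\"uger and S.~Troubetzkoy.
\newblock Local instability of orbits in polygonal and polyhedral billiards.
\newblock \emph{Comm. Math. Phys.}, 169:463--473, 1995.

\bibitem[GH97]{GH}
E.~Gutkin and N.~Haydn.
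\newblock Topological entropy of polygon exchange transformations and polygonal
billiards.
\newblock \emph{Ergodic Theory Dynam. Systems}, 17:849--867, 1997.

\bibitem[Ka87]{Ka}
A.~Katok.
\newblock The growth rate for the number of singular and periodic orbits for a
polygonal billiard.
\newblock \emph{Comm. Math. Phys.}, 111:151--160, 1987.

\bibitem[KR06]{KR}
B.~Kruglikov and M.~Rypdal.
\newblock Entropy via multiplicity.
\newblock \emph{Discrete Contin. Dyn. Syst.}, 16:395--410, 2006.
arXiv:math/0505019.

\end{thebibliography}
\end{document}
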